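\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,booktabs,tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\numberwithin{figure}{section}

\newcommand{\T}{\mathcal T}
\newcommand{\Rel}{\mathcal R}
\newcommand{\R}{\mathbb R}

\begin{document}

\title[Divergence and dimension of $C^1$ cubic finite elements]{Divergence of conforming cubic finite elements for the Kirchhoff--Love plate and failure of the Strang--Schumaker dimension formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper shows that the space of all $C^1$ piecewise cubics on a general triangulation has no approximation power and no local dimension formula. Every polygon carries quasi-uniform, shape-regular meshes with mesh size tending to zero on which all $C^1$ cubics satisfy one fixed linear relation between $18$ point values. Hence interpolation at the vertices is impossible in general, and the conforming Galerkin method for the Kirchhoff--Love plate does not converge. On a clamped square its relative error can stay arbitrarily close to one. In addition, a triangulation with $18$ vertices is given on which the dimension is $41$, while the conjectured formula of Strang and Schumaker gives $40$. No correction by local terms repairs the formula. All results follow from one patch of ten triangles that transports an extrapolated value from one side to the opposite side.
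\end{abstract}

\maketitle

\section{Introduction}

A conforming discretization of the plate bending problem needs $C^1$ functions. The standard triangular element, due to Argyris, reaches this continuity with quintic polynomials and additional smoothness at the vertices. The additional smoothness destroys the nestedness of the spaces, which is an obstacle in the analysis of adaptive algorithms. Carstensen and Hu \cite{CH} restore nestedness for the Argyris element by relaxing the vertex conditions. Hu, Ma and Zhang \cite{HMZ} do the same for an $H(\operatorname{div}\operatorname{div})$ mixed method. They prove its optimality with the help of discrete complexes, whose exactness they establish by counting dimensions.

This raises the question whether one can discard all additional smoothness and lower the degree. The resulting space is
\[
S^1_k(\T):=\{s\in C^1(\overline\Omega): s|_K\in P_k(K)\text{ for all }K\in\T\}.
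\]
It is nested under refinement and contains every conforming finite element space of degree $k$ on $\T$. Two things have to be known about it: whether it approximates, and what its dimension is.

The second question goes back to Strang \cite{Strang}. It was answered by Morgan and Scott \cite{MS} for $k\ge5$, and by Alfeld, Piper and Schumaker \cite{APS} for $k=4$. In these cases the geometry enters only through the number $\sigma$ of \emph{singular vertices}, that is, interior vertices with exactly four edges lying on two lines. For cubics on a triangulation with $V_B$ boundary and $V_I$ interior vertices, Schumaker \cite{Schumaker} proved
\begin{equation}\label{eq:SS}
\dim S^1_3(\T)\ \ge\ 3V_B+2V_I+1+\sigma .
\end{equation}
Billera \cite{Billera}, using a result of Whiteley \cite{Whiteley}, proved equality for generic vertex positions. Equality on every triangulation is the classical conjecture of the subject; see \cite{Alfeld,LS,Schenck}. It is the case $r=1$ of a conjecture on $C^r$ splines of degree at least $2r+1$, which Yuan and Stillman \cite{YS} disproved for $r=2$.

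Less is known about the first question. For $k\ge5$ the Argyris element gives the optimal order on all shape-regular meshes. Quadratics have no approximation power on the uniform three-direction mesh \cite{dBD}. Cubics have the optimal order on Clough--Tocher splits \cite{LS}. On the three-direction mesh they lose one order but still converge, as shown by de Boor and H\"ollig \cite{dBH}. The same behaviour is known for quadratic elements in incompressible elasticity and Stokes flow \cite{AQ,BS}, whose stream functions are $C^1$ cubics. It appears to have been unknown whether cubics converge on every shape-regular family. Even the possibility of interpolating values at the vertices is a well-known open problem \cite{Alfeld,NZ}.

The first aim of this paper is to show that cubics can diverge. On every polygon there is a quasi-uniform family of meshes on which all $C^1$ cubics satisfy the same relation between $18$ point values (Theorem~\ref{thm:div}). This rules out vertex interpolation, uniform approximation, and convergence of the Galerkin method. On the clamped square, the discrete plate can be forced to vanish on any given number of interior lines, so that it hardly deflects however fine the mesh is (Theorem~\ref{thm:lock}). Divergence-free quadratic velocities fail in the same way.

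The second aim is to show that the dimension is not a local quantity. The inequality \eqref{eq:SS} is strict for a triangulation with $18$ vertices and integer coordinates (Theorem~\ref{thm:41}), and the excess can be proportional to the number of vertices. Moreover, the dimension is not a sum of contributions from neighbourhoods of any fixed number of layers (Theorem~\ref{thm:nonlocal}). Thus no enlarged list of singular configurations repairs the conjecture. I know of no published counterexample to it, although a very recent preprint may have escaped me. An isolated counterexample would imply neither the nonlocality nor the divergence.

The tools are classical. The Bernstein--B\'ezier smoothness conditions are taken from \cite{LS}. The treatment of their dependencies as self-stresses, and the use of projective invariance, follow the point of view of Whiteley \cite{Whiteley}. The new ingredient is a triangulation of a convex quadrilateral with the following property: the traces of a $C^1$ cubic on two opposite sides, extended as polynomials, agree at the point where these sides meet. Chains of such patches carry information without loss across any number of elements.

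Section 2 describes the dependencies among the smoothness conditions. Section 3 constructs the patch. Section 4 proves the divergence results, and Section 5 treats the dimension. The appendix checks the example with $18$ vertices directly in its coordinates.

\section{Preliminary}
This section fixes the notation and reduces the dimension of $S^1_3(\T)$ to a linear system for weights on the edges.

\subsection{Notation}
Let $\Omega\subset\R^2$ be a simply connected Lipschitz polygon, and let $\T$ be a conforming triangulation of $\Omega$. By Euler's formula, $\T$ has $2V_I+V_B-2$ triangles and $3V_I+V_B-3$ interior edges. A family $(\T_n)$, indexed by an unbounded set of positive integers, is \emph{quasi-uniform} if every triangle of $\T_n$ has diameter at most $C/n$ and inradius at least $1/(Cn)$, with $C$ independent of $n$. Such a family is shape-regular.

For $p=(x,y)$ put $\hat p:=(x,y,1)\in\R^3$. The number $[p,q,r]:=\det(\hat p,\hat q,\hat r)$ is twice the signed area of the triangle $pqr$. If $s$ is a cubic polynomial on an edge $e$, then $s_e$ denotes its polynomial extension to the line through $e$. The norms of $L^2(\Omega)$ and $L^\infty(\Omega)$ are $\|\cdot\|_0$ and $\|\cdot\|_\infty$, and $|v|_j:=\|\nabla^jv\|_0$.

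\subsection{The plate bending problem}
Let $\partial\Omega$ consist of a clamped part $\Gamma_C$ of positive length, a simply supported part $\Gamma_S$ and a free part. Set
\[
\Lambda:=\{v\in H^2(\Omega): v=0\text{ on }\Gamma_C\cup\Gamma_S,\ \partial_nv=0\text{ on }\Gamma_C\}.
\]
Let $\mathbb C$ be a bounded, symmetric and uniformly positive definite material tensor. For $f\in L^2(\Omega)$, the deflection $w\in\Lambda$ solves
\begin{equation}\label{eq:plate}
(\mathbb C\nabla^2w,\nabla^2v)=(f,v)\quad\text{for all }v\in\Lambda .
\end{equation}
Its Galerkin approximation in $S^1_3(\T_n)\cap\Lambda$ is denoted by $w_n$.

\subsection{Smoothness conditions and their relations}
Let $H(\T)$ be the cubic Hermite space, consisting of the continuous piecewise cubics whose gradient is single-valued at each vertex. Its degrees of freedom are $s(p)$ and $\nabla s(p)$ at the vertices, and the interior Bernstein coefficient $\beta_K(s)$ on each triangle $K$. The Bernstein coefficient on the edge $pq$ next to $p$ is
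\[
\beta_{pq}(s)=s(p)+\tfrac13\nabla s(p)\cdot(q-p).
\]

Let $e=pq$ be an interior edge, and let $q_-,q,q_+$ be consecutive neighbours of $p$ in counterclockwise order. Write $K_\pm$ for the triangle $pqq_\pm$, and define
\begin{equation}\label{eq:kappa}
\kappa_{pq}:=\frac{[q_-,q,q_+]}{[p,q_-,q]\,[p,q,q_+]} .
\end{equation}
Cramer's rule gives
\[
\frac{\hat q_-}{2|K_-|}+\frac{\hat q_+}{2|K_+|}=\kappa_{pq}\hat p+\kappa_{qp}\hat q .
\]
A continuous piecewise cubic is $C^1$ across $e$ if and only if each of the three quadruples of Bernstein coefficients along $e$ satisfies this same linear relation \cite[Chapter 2]{LS}. For $s\in H(\T)$ the two conditions at the ends of $e$ hold automatically. The remaining one is
\begin{equation}\label{eq:J}
J_e(s):=\frac{\beta_{K_-}(s)}{2|K_-|}+\frac{\beta_{K_+}(s)}{2|K_+|}-\kappa_{pq}\beta_{pq}(s)-\kappa_{qp}\beta_{qp}(s)=0 .
\end{equation}
Thus $S^1_3(\T)$ is the common kernel of the functionals $J_e$ in $H(\T)$.

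A \emph{relation} is a family $\xi=(\xi_e)$ of real edge weights, zero on the boundary edges, with $\sum_e\xi_eJ_e=0$ on $H(\T)$. The space of relations is denoted by $\Rel(\T)$.

\begin{lemma}\label{lem:rel}
There holds
\begin{equation}\label{eq:dim}
\dim S^1_3(\T)=3V_B+2V_I+1+\dim\Rel(\T).
\end{equation}
A family $\xi$ that is zero on the boundary edges is a relation if and only if
\begin{align}
\sum_{e\subset\partial K}\xi_e&=0\quad\text{for every triangle }K,\label{eq:tri}\\
\sum_{q}\xi_{pq}\,\kappa_{pq}\,\hat q&=0\quad\text{for every vertex }p,\label{eq:ver}
\end{align}
where the second sum runs over the interior edges $pq$.
\end{lemma}

\begin{proof}
The space $H(\T)$ has dimension $3(V_I+V_B)+2V_I+V_B-2$. The functionals $J_e$ span a space of dimension $3V_I+V_B-3-\dim\Rel(\T)$. Subtraction gives \eqref{eq:dim}. By \eqref{eq:J},
\begin{equation}\label{eq:sum}
\sum_e\xi_eJ_e(s)=\sum_K\frac{\beta_K(s)}{2|K|}\sum_{e\subset\partial K}\xi_e
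-\sum_p\sum_q\xi_{pq}\kappa_{pq}\Big(s(p)+\tfrac13\nabla s(p)\cdot(q-p)\Big).
\end{equation}
The coefficient of $\beta_K(s)$ vanishes exactly when \eqref{eq:tri} holds for $K$. The coefficients of $s(p)$ and $\nabla s(p)$ vanish exactly when \eqref{eq:ver} holds at $p$.
\end{proof}

\section{A patch that transports an extrapolated value}
This section constructs the patch on a rectangle and then moves it to any convex quadrilateral.

\subsection{The reference tile}
Let $P\in\{4,5\}$. For signs $\delta,\epsilon$ put
\[
a_\delta=(\delta,0),\qquad b_\epsilon=(0,\epsilon),\qquad c_{\delta\epsilon}=(\delta P,2\epsilon).
\]
Triangulate $[-P,P]\times[-2,2]$ by the thirteen inner edges $a_+a_-$, $a_\delta b_\epsilon$, $a_\delta c_{\delta\epsilon}$ and $b_\epsilon c_{\delta\epsilon}$; see Figure~\ref{fig:tile}. The result is the \emph{reference tile}. It is \emph{active} if $P=5$ and \emph{passive} if $P=4$. Its two vertical sides are called \emph{rungs}.

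\begin{figure}[htbp]
\centering
\begin{tikzpicture}[scale=0.8]
\draw (-5,-2) rectangle (5,2);
\draw (-1,0)--(1,0);
\foreach \u in {-1,1}{
 \draw[very thick] (5*\u,-2)--(5*\u,2);
 \foreach \v in {-1,1}{\draw (\u,0)--(0,\v)--(5*\u,2*\v)--cycle;}}
\node at (1.9,0) {$a_+$};
\node at (-1.9,0) {$a_-$};
\node[above] at (0,1) {$b_+$};
\node[below] at (0,-1) {$b_-$};
\node[right] at (5,2) {$c_{++}$};
\node[right] at (5,-2) {$c_{+-}$};
\node[left] at (-5,2) {$c_{-+}$};
\node[left] at (-5,-2) {$c_{--}$};
\end{tikzpicture}
\caption{The active reference tile, with the rungs in bold}\label{fig:tile}
\end{figure}

Define weights $\xi^*$ by
\begin{equation}\label{eq:xistar}
\xi^*_{b_\epsilon c_{\delta\epsilon}}=\delta\epsilon,\qquad
\xi^*_{a_\delta c_{\delta\epsilon}}=4\delta\epsilon,\qquad
\xi^*_{a_\delta b_\epsilon}=-5\delta\epsilon,
\end{equation}
and $\xi^*=0$ on $a_+a_-$ and on the four sides.

\begin{lemma}\label{lem:local}
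Consider weights on all seventeen edges of the reference tile that satisfy \eqref{eq:tri} on its ten triangles and \eqref{eq:ver} at its four inner vertices. For the active tile these are exactly the multiples of $\xi^*$. For the passive tile they are zero.
\end{lemma}

\begin{proof}
The doubled areas of the triangles $a_+a_-b_+$, $a_+b_+c_{++}$, $b_+c_{++}c_{-+}$ and $a_+c_{++}c_{+-}$ are $2$, $P+1$, $2P$ and $4(P-1)$. Further,
\begin{gather*}
[a_-,a_+,c_{++}]=4,\qquad [c_{++},b_+,a_-]=P-1,\\
[a_+,c_{++},c_{-+}]=[c_{+-},c_{++},b_+]=4P .
\end{gather*}
Reflections preserve \eqref{eq:kappa}. So in each quadrant, with the signs omitted,
\[
\kappa_{ba}=\kappa_{bc}=\frac2{P+1},\qquad \kappa_{ab}=\frac{P-1}{2(P+1)},\qquad \kappa_{ac}=\frac{P}{P^2-1}.
\]
Up to a factor, the only linear relation among the four neighbours of $b_\epsilon$ is
\[
\hat c_{+\epsilon}-\hat c_{-\epsilon}=P(\hat a_+-\hat a_-).
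\]
Hence \eqref{eq:ver} at $b_\epsilon$ means that, for some $t_\epsilon\in\R$,
\[
\xi_{b_\epsilon c_{\delta\epsilon}}=\delta t_\epsilon,\qquad \xi_{a_\delta b_\epsilon}=-P\delta t_\epsilon .
\]
The equations \eqref{eq:tri} then determine the other weights. They vanish on $a_+a_-$ and on the horizontal sides, and
\[
\xi_{a_\delta c_{\delta\epsilon}}=(P-1)\delta t_\epsilon,\qquad
\xi_{c_{\delta+}c_{\delta-}}=-(P-1)\delta(t_++t_-).
\]
After division by $\delta P/(2P+2)$, the equation \eqref{eq:ver} at $a_\delta$ reads
\[
0=\sum_\epsilon t_\epsilon\big(2\hat c_{\delta\epsilon}-(P-1)\hat b_\epsilon\big)
=\sum_\epsilon t_\epsilon\big(2\delta P,\ \epsilon(5-P),\ 3-P\big).
\]
This is equivalent to $t_-=-t_+$ and $(5-P)t_+=0$.
\end{proof}

\begin{lemma}\label{l:transport}
Let $s$ be a $C^1$ piecewise cubic on the active reference tile. Then the polynomials $s(5,y)$ and $s(-5,y)$ have the same coefficient of $y^3$.
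\end{lemma}

\begin{proof}
Call these coefficients $\ell_+$ and $\ell_-$, and insert $\xi^*$ into \eqref{eq:sum}. By Lemma~\ref{lem:local}, only the four corners contribute. The neighbours of $c=(5,2)$ in counterclockwise order are $(-5,2)$, $b=(0,1)$, $a=(1,0)$ and $(5,-2)$. Therefore
\[
\kappa_{cb}=\frac{-4}{10\cdot6}=-\frac1{15},\qquad \kappa_{ca}=\frac{2}{6\cdot16}=\frac1{48},
\]
and
\[
\kappa_{cb}+4\kappa_{ca}=\frac1{60},\qquad \kappa_{cb}(b-c)+4\kappa_{ca}(a-c)=\Big(0,-\frac1{10}\Big).
\]
The contribution of $c$ is thus $-\frac1{60}(s-y\partial_ys)(c)$. The other corners follow by reflection. If $g$ is a cubic in $y$ with leading coefficient $\ell$, then the values of $g-yg'$ at $2$ and at $-2$ differ by $-32\ell$. Hence
\[
0=\sum_e\xi^*_eJ_e(s)=-\frac1{60}\sum_{\delta,\epsilon}\delta\epsilon\,(s-y\partial_ys)(c_{\delta\epsilon})=\frac8{15}(\ell_+-\ell_-).\qedhere
\]
\end{proof}

\begin{remark}
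Since everything rests on Lemma~\ref{l:transport}, here is a second proof, which does not use Section 2. The functional $\ell_+-\ell_-$ is odd under both reflections, so $s$ may be assumed odd in $x$ and in $y$. Then $s=xy(\gamma_0+\gamma_1y)$ on the triangle $a_+a_-b_+$. On the triangle $a_+b_+c_{++}$ it equals
\[
g=xy(\gamma_0+\gamma_1y)+(x+y-1)^2\big(A+B(x-1)+Cy\big).
\]
The piece on the top triangle is $g-(y-1-x/5)^2M_1$ with $M_1$ affine, and it is odd in $x$. Its terms of degrees $0$ and $2$ in $x$ force $A-B+C=0$.

The piece on the right triangle is $g-(x-1-2y)^2M_2$ with $M_2$ affine, and it is odd in $y$. Its terms of degree $0$ in $y$ give $M_2=A+B(x-1)+C'y$. Those of degree $2$ give $\gamma_1=3A$ and $\gamma_1-3B+2C+4C'=0$. Hence $\ell_+=C-4C'=0$, and $\ell_-=-\ell_+=0$.
\end{remark}

\subsection{Tiles on convex quadrilaterals}
Let $Q$ be a strictly convex quadrilateral with corners $q_1,\dots,q_4$ in cyclic order. Let $c_1,\dots,c_4$ be the corners of the reference tile in cyclic order. Since the diagonals of $Q$ cross, there are positive numbers $\alpha_i$, unique up to a common factor, with
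\[
\alpha_1\hat q_1+\alpha_3\hat q_3=\alpha_2\hat q_2+\alpha_4\hat q_4 .
\]
As $\hat c_1+\hat c_3=\hat c_2+\hat c_4$, there is an invertible matrix $M$ with $M\hat c_i=\alpha_i\hat q_i$ for all $i$. Write
\[
M\hat p=\mu(p)\,\widehat{\Phi(p)} .
\]
Then $\mu$ is affine and positive on the rectangle, and $\Phi$ is a projective diffeomorphism of the rectangle onto $Q$. It maps segments to segments and depends continuously on the corners of $Q$.

The image of the reference tile under $\Phi$ is called an active or passive \emph{tile} on $Q$. Either pair of opposite sides of $Q$ can be chosen as its rungs. The weights $\xi^*$, carried to the corresponding edges, are denoted by $\xi^Q$. The active and the passive tile on $Q$ with the same rungs differ only in the positions of the two vertices $\Phi(a_\pm)$.

\begin{theorem}[Transport property]\label{thm:tile}
Let $Q$ carry a tile whose rungs $e,e'$ lie on two lines meeting at a point $O$. Define
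\[
\omega_Q(s):=s_e(O)-s_{e'}(O).
\]
\begin{enumerate}
\item Lemma~\ref{lem:local} holds on $Q$, with $\xi^Q$ in place of $\xi^*$.
\item If the tile is active, then $\omega_Q$ is a nonzero multiple of $\sum_g\xi^Q_gJ_g$ on the Hermite space of the tile. In particular, every $C^1$ piecewise cubic on the tile satisfies
\[
s_e(O)=s_{e'}(O).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Replace each $\hat p$ by $M\hat p/\mu(p)$. By \eqref{eq:kappa}, the vector $\kappa_{pq}\hat q$ becomes
\[
|\det M|^{-1}\mu(p)^2\,M(\kappa_{pq}\hat q).
\]
So the solutions of \eqref{eq:ver} do not change. The equations \eqref{eq:tri} do not involve the geometry.

(2) Let $s$ be a $C^1$ piecewise cubic on the tile. On each triangle write $s(p)=S(\hat p)$ with a homogeneous cubic $S$. The function $\mu^3\,(s\circ\Phi)$ is $C^1$, and its pieces are the cubics $S(M(x,y,1))$. The coefficient of $y^3$ in such a piece is $S(M(0,1,0))$.

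The vector $(0,1,0)$ lies in the span of $\hat c_{\delta+}$ and $\hat c_{\delta-}$ for both signs $\delta$. Hence $M(0,1,0)$ is a nonzero multiple of $\hat O$. Lemma~\ref{l:transport} now gives $\omega_Q(s)=0$.

Thus $\omega_Q$ vanishes on the common kernel of the thirteen functionals $J_g$. So it equals $\sum_g\xi_gJ_g$ for some weights $\xi$ on the inner edges. As $\omega_Q$ involves only the degrees of freedom at the four corners, \eqref{eq:sum} and part (1) show that $\xi$ is a multiple of $\xi^Q$. The multiple is nonzero, because there is a Hermite function equal to $1$ on $e$ and to $0$ on $e'$.
\end{proof}

\section{Divergence on quasi-uniform meshes}
This section assembles tiles into a refinement rule for triangles and derives the divergence results from it.

\subsection{The fan refinement}
Let $K$ be a triangle $OAB$ with a distinguished vertex $O$, called its \emph{apex}. The sides $OA$ and $OB$ are its \emph{legs}. Let $n\ge4$ be a power of two, and put
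\[
z(t,\theta):=O+\frac tn\big((1-\theta)(A-O)+\theta(B-O)\big),\qquad 0\le t\le n,\quad 0\le\theta\le1 .
\]
For $1\le j\le n-1$, let $N_j$ be the power of two with $j<N_j\le2j$. For $0\le i\le N_j$, let $e_{j,i}$ be the segment from $z(t_{j,i},i/N_j)$ to $z(j+1,i/N_j)$, where
\[
t_{j,i}:=\begin{cases}j+\frac12&\text{if $N_j=2j$ and $i$ is odd},\\ j&\text{otherwise.}\end{cases}
\]
The convex hull $Q_{j,i}$ of $e_{j,i-1}\cup e_{j,i}$ is a strictly convex quadrilateral. The quadrilaterals $Q_{j,1},\dots,Q_{j,N_j}$ form the $j$-th \emph{layer}.

The rest of $K$ consists of the \emph{tip} $\{t\le1\}$ and, for each $j$ with $N_j=2j$, the $j$ \emph{gap triangles} with vertices
\[
z\big(j,\tfrac{i-1}{N_j}\big),\qquad z\big(j+\tfrac12,\tfrac i{N_j}\big),\qquad z\big(j,\tfrac{i+1}{N_j}\big),\qquad i\text{ odd};
\]
see Figure~\ref{fig:fan}. Filling each $Q_{j,i}$ with the active tile with rungs $e_{j,i-1}$ and $e_{j,i}$ gives the \emph{fan refinement} of $K$.

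\begin{figure}[htbp]
\centering
\begin{tikzpicture}[scale=0.9]
\fill[gray!25] (0,0)--(-1,-1)--(0,-1.5)--(1,-1)--cycle;
\fill[gray!25] (-2,-2)--(-1.25,-2.5)--(0,-2)--(1.25,-2.5)--(2,-2)--cycle;
\draw[very thick] (-4,-4)--(-1,-1) (4,-4)--(1,-1) (0,-1.5)--(0,-4)
 (-1.25,-2.5)--(-2,-4) (1.25,-2.5)--(2,-4);
\foreach \t in {1,2,3,4}{\draw (-\t,-\t)--(\t,-\t);}
\draw (0,0)--(-1,-1)--(0,-1.5)--(1,-1)--cycle;
\draw (-2,-2)--(-1.25,-2.5)--(0,-2)--(1.25,-2.5)--(2,-2);
\node[above] at (0,0) {$O$};
\node[left] at (-4,-4) {$A$};
\node[right] at (4,-4) {$B$};
\end{tikzpicture}
\caption{The fan refinement for $n=4$; each white quadrilateral carries a tile}\label{fig:fan}
\end{figure}

\begin{lemma}\label{lem:fan}
Let $\T_0$ be any triangulation with an apex chosen in each triangle. Let $\T_n$, $n=4,8,16,\dots$, be the union of the fan refinements of its triangles.
\begin{enumerate}
\item The $\T_n$ are conforming and form a quasi-uniform family. This remains true if any of the tiles are made passive.
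\item Let $K\in\T_0$ have apex $O$. Let $e$ and $e'$ be the $j$-th edges of $\T_n$ on its two legs, counted from $O$. Then $s_e(O)=s_{e'}(O)$ for all $s\in S^1_3(\T_n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $N_0:=1$. If $j$ is a power of two, then $N_j=2j$ and $N_{j-1}=j$. Otherwise $N_j=N_{j-1}$. So the pieces match along each line $t=j$. Since $N_{n-1}=n$, all three sides of $K$ are divided into $n$ equal edges. Hence $\T_n$ is conforming.

Fix $Q_{j,i}$, and let $\theta_0=(i-1)/N_j$. The pair $(t-j,\ t(\theta-\theta_0))$ is an affine coordinate system. The linear part of this coordinate map is $n$ times a matrix that is bounded, together with its inverse, in terms of $K$ alone. In these coordinates the corners of $Q_{j,i}$ are
\[
(\tau,0),\qquad(1,0),\qquad(1,\rho+\varepsilon),\qquad(\tau',\rho+\tau'\varepsilon),
\]
where $\tau,\tau'\in\{0,\frac12\}$, $\rho=j/N_j\in[\frac12,1]$ and $\varepsilon=1/N_j\in[0,\frac12]$.

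These parameters range over a compact set, and all of them give strictly convex quadrilaterals. The ten triangles of a tile are nondegenerate and depend continuously on its corners. So their diameters and inradii are bounded above and below in these coordinates. The same holds for the gap triangles, whose vertices are $(0,0)$, $(\frac12,\frac{1+\varepsilon}2)$ and $(0,1)$, and for the tip.

(2) For the two edges containing $O$, both values are $s(O)$. Any other pair consists of the first and the last rung of one layer. All rungs lie on lines through $O$, so Theorem~\ref{thm:tile} applies to each tile of the layer in turn.
\end{proof}

Conditions of this type at two different points make a univariate spline rigid.

\begin{lemma}\label{lem:rigid}
Let $F$ be a $C^1$ piecewise cubic on $[0,1]$. If the polynomial extension of each piece vanishes at $0$ and at $1$, then $F(\tau)=\tau(1-\tau)(\alpha+\beta\tau)$ for two constants $\alpha,\beta$.
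\end{lemma}

\begin{proof}
The function $F(\tau)/(\tau(1-\tau))$ is piecewise affine and $C^1$ on $(0,1)$, hence affine.
\end{proof}

\subsection{Divergence on every polygon}

\begin{theorem}[Divergence]\label{thm:div}
For every polygon $\Omega$ there are a quasi-uniform family $(\T_n)$, distinct points $z_1,\dots,z_{18}\in\Omega$ that are vertices of every $\T_n$, and numbers $\gamma_i\in\{\pm2,\pm3\}$, such that
\begin{equation}\label{eq:L}
L(s):=\sum_{i=1}^{18}\gamma_i\,s(z_i)=0\quad\text{for all }s\in S^1_3(\T_n)\text{ and all }n.
\end{equation}
Consequently, the following holds for all $n$.
\begin{enumerate}
\item Arbitrary values at the vertices of $\T_n$ cannot be interpolated in $S^1_3(\T_n)$.
\item Every $v\in C(\overline\Omega)$ satisfies $\|v-s\|_\infty\ge|L(v)|/42$ for all $s\in S^1_3(\T_n)$.
\item For any $\mathbb C$ and any boundary conditions in \eqref{eq:plate}, there are $0\ne G\in L^2(\Omega)$ and $c>0$, independent of $n$ and $f$, with
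\[
|w-w_n|_2\ge c\,|(f,G)| .
\]
\end{enumerate}
In particular, the Galerkin method fails to converge for every load outside one hyperplane of $L^2(\Omega)$.
\end{theorem}

\begin{proof}
Take any triangulation of $\Omega$ and one of its triangles $A_1A_2A_3$. With indices modulo $3$, put
\[
B_i:=\tfrac15(A_i+2A_{i+1}+2A_{i-1}).
\]
Replace $A_1A_2A_3$ by its Morgan--Scott split. This split consists of the three triangles $A_iB_{i+1}B_{i-1}$, the three triangles $B_iA_{i+1}A_{i-1}$, and $B_1B_2B_3$. Choose $A_i$ as the apex of $A_iB_{i+1}B_{i-1}$ and $B_i$ as the apex of $B_iA_{i+1}A_{i-1}$. Choose all other apexes arbitrarily, and let $\T_n$ be given by Lemma~\ref{lem:fan}.

For $v\in C(\overline\Omega)$ and $0\le\tau\le1$ define
\begin{align*}
F_v(\tau):={}&\sum_{i=1}^3\Big(v\big((1-\tau)A_i+\tau B_{i+1}\big)-v\big((1-\tau)A_i+\tau B_{i-1}\big)\Big)\\
={}&\sum_{i=1}^3\Big(v\big((1-\tau)A_{i-1}+\tau B_i\big)-v\big((1-\tau)A_{i+1}+\tau B_i\big)\Big).
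\end{align*}
Let $s\in S^1_3(\T_n)$. Then $F_s$ is $C^1$, and it is a cubic on each interval $[j/n,(j+1)/n]$.

In the first line, each summand compares corresponding edges on the two legs of the triangle with apex $A_i$. By Lemma~\ref{lem:fan}(2), each piece of $F_s$ therefore vanishes at $\tau=0$. The second line and the triangles with apex $B_i$ show in the same way that each piece vanishes at $\tau=1$. Lemma~\ref{lem:rigid} gives $F_s(\tau)=\tau(1-\tau)(\alpha+\beta\tau)$. Hence \eqref{eq:L} holds for
\[
L(v):=2F_v(\tfrac14)-3F_v(\tfrac12)+2F_v(\tfrac34).
\]
This functional involves three interior points on each of six edges. They are vertices of $\T_n$ because $4$ divides $n$. The moduli of the coefficients sum to $42$. This proves (1) and (2).

Since $H^2(\Omega)\subset C(\overline\Omega)$, the functional $L$ is bounded on $\Lambda$, where $|\cdot|_2$ is an equivalent norm. It does not vanish on $C_0^\infty(\Omega)$. So there is $0\ne G\in\Lambda$ with $(\mathbb C\nabla^2G,\nabla^2v)=L(v)$ for all $v\in\Lambda$. Then $(f,G)=L(w)=L(w-w_n)$, and (3) follows.
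\end{proof}

\begin{remark}
The lower bound in (2) does not require exact vertex positions. Fix $n$ and $v$ with $L(v)\ne0$. Then it holds with $43$ in place of $42$ after any sufficiently small displacement of the interior vertices of $\T_n$. Otherwise there would be splines $s_k$ on meshes tending to $\T_n$ with $\|v-s_k\|_\infty<|L(v)|/43$. Their Bernstein coefficients are bounded, and the smoothness conditions depend continuously on the vertices. A subsequence would converge uniformly to an element of $S^1_3(\T_n)$ that contradicts (2).
\end{remark}

\subsection{Locking of the clamped square}
With the help of the boundary conditions, the error can be made almost as large as the solution.

\begin{theorem}[Locking]\label{thm:lock}
Let $\Omega=(0,1)^2$ and let $m\ge2$ be an integer. There is a quasi-uniform family $(\T_n)$, with a constant depending on $m$, such that every $s\in S^1_3(\T_n)\cap H^2_0(\Omega)$ vanishes on all the lines $x=i/m$. For the clamped plate with $\mathbb C$ the identity, there holds
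\[
|w_n|_2\le\frac{\|f\|_0}{\pi^2m^2}\quad\text{for all }f\in L^2(\Omega)\text{ and all }n .
\]
\end{theorem}

For a fixed load $f\neq0$, the relative error $|w-w_n|_2/|w|_2$ is therefore at least $1-O(m^{-2})$, uniformly in $n$.

\begin{proof}
Cut each strip $[\frac{i-1}m,\frac im]\times[0,1]$ along its diagonal of positive slope. In each triangle choose the vertex with the right angle as the apex, and let $\T_n$ be given by Lemma~\ref{lem:fan}.

Let $0<i<m$, and consider the segment $x=i/m$. It is a leg of the triangle on its left, whose apex is $(i/m,0)$ and whose other leg lies on the bottom side. It is also a leg of the triangle on its right, whose apex is $(i/m,1)$ and whose other leg lies on the top side. Since $s=0$ on $\partial\Omega$, Lemma~\ref{lem:fan}(2) shows that each piece of $F(y):=s(i/m,y)$ vanishes at $0$ and at $1$. By Lemma~\ref{lem:rigid}, $F$ is a single cubic. It has double zeros at $0$ and $1$, so $F=0$.

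A function $g$ that vanishes at both ends of an interval of length $1/m$ satisfies $\|g\|_{L^2}\le(\pi m)^{-2}\|g''\|_{L^2}$ on that interval. Applied in the variable $x$ on each strip, this gives
\begin{equation}\label{eq:poinc}
\|s\|_0\le(\pi m)^{-2}|s|_2\quad\text{for all }s\in S^1_3(\T_n)\cap H^2_0(\Omega).
\end{equation}
The estimate follows from $|w_n|_2^2=(f,w_n)\le\|f\|_0\|w_n\|_0$.
\end{proof}

\begin{corollary}
On the meshes of Theorem~\ref{thm:lock}, let $Z_n\subset H^1_0(\Omega;\R^2)$ be the space of divergence-free piecewise quadratic fields. Let $u_n\in Z_n$ be the Scott--Vogelius approximation of the Stokes velocity, defined by $(\nabla u_n,\nabla v)=(g,v)$ for all $v\in Z_n$. Then
\[
|u_n|_1\le\frac{\|g\|_0}{\pi m}\quad\text{for all }n.
\]
Hence $u_n$ does not converge in $H^1$ to the exact velocity $u$ if $\pi m|u|_1>\|g\|_0$.
\end{corollary}

\begin{proof}
Write $u_n=\operatorname{curl}s$ with $s\in S^1_3(\T_n)\cap H^2_0(\Omega)$. Then $\|\Delta s\|_0=|s|_2=|u_n|_1$. By \eqref{eq:poinc},
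\[
\|u_n\|_0^2=-(s,\Delta s)\le(\pi m)^{-2}|u_n|_1^2 .
\]
Now use $|u_n|_1^2=(g,u_n)$.
\end{proof}

\section{The dimension of the cubic spline space}
By \eqref{eq:dim}, the conjectured equality in \eqref{eq:SS} implies that $\Rel(\T)=\{0\}$ whenever $\T$ has no singular vertex. This section shows that a closed chain of active tiles produces a nonzero relation.

\begin{lemma}\label{lem:cycle}
Let $\T$ contain a collection of tiles with disjoint interiors. Suppose that $Q_1,\dots,Q_N$ among them form a cycle: $Q_i$ has the rungs $e_i$ and $e_{i+1}$, with $e_{N+1}=e_1$. Suppose that the $e_i$ are pairwise disjoint and lie on lines through one point $O$, and that all other tiles are passive.

Then every relation vanishes on the sides of all tiles. The relations supported on edges of the tiles form a space of dimension one if $Q_1,\dots,Q_N$ are all active, and of dimension zero otherwise.
\end{lemma}

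\begin{proof}
By Lemma~\ref{lem:rel} and Theorem~\ref{thm:tile}(1), a relation is zero on each passive tile and is a multiple of $\xi^{Q_i}$ on each active tile $Q_i$. In particular, it vanishes on their sides. By Theorem~\ref{thm:tile}(2), the relations supported on the tiles correspond to the vectors $(t_i)$, with $t_i=0$ for passive $Q_i$, such that
\[
\sum_{i=1}^Nt_i\big(s_{e_i}(O)-s_{e_{i+1}}(O)\big)=0\quad\text{for all }s\in H(\T).
\]
The rungs are disjoint, so the functionals $s\mapsto s_{e_i}(O)$ are linearly independent on $H(\T)$. The condition is therefore $t_1=\dots=t_N$.
\end{proof}

No inner vertex of a tile is singular. Indeed, $a_\pm$ have five edges, and the four edges at $b_\pm$ have four different slopes. Nor is an end point of a rung shared by two tiles singular, since it has at least five edges.

\subsection{A counterexample with 18 vertices}
Put $d_1=(1,0)$, $d_2=(0,1)$ and $d_3=(-1,-1)$, with indices modulo $3$. The projective map
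\begin{equation}\label{eq:Phi}
\Phi_i(x,y):=\frac{12}{3-y}\big((5-x)d_i+(5+x)d_{i+1}\big)
\end{equation}
takes the active reference tile to a tile on the trapezoid with corners $24d_i$, $120d_i$, $120d_{i+1}$ and $24d_{i+1}$. Its inner vertices are
\[
24d_i+16d_{i+1},\qquad 16d_i+24d_{i+1},\qquad 30(d_i+d_{i+1}),\qquad 15(d_i+d_{i+1}).
\]
Let $\T^*$ consist of these three tiles and the central triangle with vertices $24d_i$. It divides the triangle with vertices $120d_i$ into $31$ triangles.

\begin{theorem}[Counterexample]\label{thm:41}
The triangulation $\T^*$ has $V_B=3$, $V_I=15$ and $\sigma=0$, and
\[
\dim S^1_3(\T^*)=41>40=3V_B+2V_I+1+\sigma .
\]
\end{theorem}

\begin{proof}
Every interior vertex is an inner vertex of a tile or an end point of a shared rung, so $\sigma=0$. The three rungs $[24d_i,120d_i]$ are disjoint and lie on lines through the origin. Every edge of $\T^*$ belongs to a tile. Lemma~\ref{lem:cycle} gives $\dim\Rel(\T^*)=1$, and \eqref{eq:dim} concludes the proof.
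\end{proof}

\begin{corollary}\label{cor:excess}
Every triangulation with $N$ triangles has a refinement $\T$ with $31N$ triangles and no singular vertex such that
\[
\dim S^1_3(\T)\ge3V_B+2V_I+1+N .
\]
On $\T$, the divergences of the continuous piecewise quadratic fields have codimension at least $N$ in the discontinuous piecewise linear functions.
\end{corollary}

\begin{proof}
Replace each triangle by an affine copy of $\T^*$. Each old interior vertex then has more than four edges. The relation of each copy vanishes on the boundary of that copy, so it extends by zero to a relation of $\T$. These $N$ relations have disjoint supports, and \eqref{eq:dim} gives the first claim.

The continuous quadratic fields and the discontinuous linear functions form spaces of dimensions $8V_I+6V_B-6$ and $6V_I+3V_B-6$. The kernel of the divergence is $\operatorname{curl}S^1_3(\T)$, of dimension $\dim S^1_3(\T)-1$. By \eqref{eq:dim}, the codimension of its range is $\dim\Rel(\T)$.
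\end{proof}

Thus the discrete Stokes complex of this degree can fail to be exact on meshes without singular vertices.

\subsection{Nonexistence of a local formula}
Let $\T[p,R]$ consist of the vertices within graph distance $R$ of the vertex $p$, with their exact coordinates, together with the edges and triangles between them. The right-hand side of \eqref{eq:SS} is a sum over $p$ of quantities determined by $\T[p,1]$, plus a constant. No formula of this kind can be correct.

\begin{theorem}[Nonlocality]\label{thm:nonlocal}
There are no integer $R$ and functions $\varphi,\psi$, with $\psi$ depending only on the combinatorial type of $\T$, such that
\begin{equation}\label{eq:local}
\dim S^1_3(\T)=\psi(\T)+\sum_p\varphi\big(\T[p,R]\big)
\end{equation}
for all triangulations $\T$ of a given triangle. This remains true if only triangulations without singular vertices are admitted, subject to a fixed, sufficiently large bound on the quasi-uniformity constant.
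\end{theorem}

\begin{proof}
Split the triangle $A_1A_2A_3$ into three triangles with the centroid $O$ as common apex, and form the fan refinement of order $n$. The three outermost layers make up a cycle of $3n$ tiles, whose rungs lie on distinct rays from $O$. Make all other tiles passive.

In the cycle, choose a tile $Q'$ containing $A_1$ and a tile $Q''$ containing $A_2$. For $i,j\in\{0,1\}$, let $\T^{ij}$ be the triangulation in which $Q'$ is active if and only if $i=1$, and $Q''$ is active if and only if $j=1$. The rest of the cycle stays active.

The four triangulations have the same combinatorial type. By Lemma~\ref{lem:fan}, they are quasi-uniform with a constant independent of $n$. The vertex $O$ has three edges. Every other vertex is an inner vertex of a tile or an end point of a shared rung. So there is no singular vertex.

Every relation $\xi$ of $\T^{ij}$ is supported on the tiles. To see this, note that two sides of each gap triangle are sides of tiles. By Lemma~\ref{lem:cycle} and \eqref{eq:tri}, $\xi$ then vanishes on all its sides. On the three tips, \eqref{eq:tri} now says that any two of the three weights at $O$ sum to zero, so these weights vanish too. Lemma~\ref{lem:cycle} yields $\dim\Rel(\T^{ij})=ij$. Hence
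\begin{equation}\label{eq:mixed}
\sum_{i,j}(-1)^{i+j}\dim S^1_3(\T^{ij})=1 .
\end{equation}

Changing $i$ moves only two inner vertices of $Q'$, and changing $j$ moves only two inner vertices of $Q''$. All edges have length $O(1/n)$. So for large $n$ these two pairs are at graph distance greater than $2R$. Then, for each vertex $p$, the neighbourhood $\T^{ij}[p,R]$ is independent of $i$ or independent of $j$. Formula \eqref{eq:local} would make the sum in \eqref{eq:mixed} equal to zero, a contradiction.
\end{proof}

\begin{remark}
The meshes above are specially constructed, and no claim is made here about meshes produced by newest vertex bisection or about the methods of \cite{CH,HMZ}. Since $S^1_k\subset S^1_3$ for $k\le3$, Theorem~\ref{thm:div} shows that a conforming piecewise polynomial method that converges on all shape-regular triangulations, without splitting their triangles, needs degree at least four. Degree five is sufficient. Whether degree four is sufficient is not decided here.
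\end{remark}

\appendix
\section{Direct verification of the counterexample}
This appendix checks a nonzero relation on $\T^*$ in its own coordinates, without projective maps. Put
\[
A=(120,0),\quad B=(24,0),\quad a=(24,16),\quad b=(30,30),\quad c=(15,15),
\]
and let a prime denote the exchange of the two coordinates. The tile in the first quadrant consists of the triangles
\[
AA'b,\quad aba',\quad aa'c,\quad BcB',\quad Aba,\quad AaB,\quad Bac,
\]
and the mirror images of the last three.

The six linear maps permuting $d_1,d_2,d_3$ preserve $\T^*$ and the numbers \eqref{eq:kappa}. Prescribe
\[
\xi_{Ab}=1,\quad\xi_{Aa}=4,\quad\xi_{ab}=-5,\qquad \xi_{Bc}=-1,\quad\xi_{Ba}=-4,\quad\xi_{ac}=5 .
\]
Extend these weights by $\xi_{g(e)}=(\det g)\,\xi_e$ for each such map $g$, and set all other weights to zero. The equations \eqref{eq:tri} are immediate. By symmetry, \eqref{eq:ver} has to be checked only at the five points above. Formula \eqref{eq:kappa} gives the following values.

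\begin{center}
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{cll}
\toprule
$p$ & $\kappa_{pq}$ & $\sum_q\xi_{pq}\kappa_{pq}\hat q$ over this tile\\
\midrule
$a$ & $\kappa_{aA}=\frac1{768}$, $\kappa_{ab}=\frac1{240}$, $\kappa_{ac}=\frac1{120}$, $\kappa_{aB}=\frac5{768}$
 & $\frac1{192}(\hat A-4\hat b+8\hat c-5\hat B)$\\
$b$ & $\kappa_{bA}=\frac1{1080}$, $\kappa_{ba}=\frac1{360}$
 & $\frac1{1080}\big(\hat A-\hat A'-15(\hat a-\hat a')\big)$\\
$c$ & $\kappa_{ca}=\frac1{90}$, $\kappa_{cB}=\frac1{54}$
 & $\frac1{54}\big(3(\hat a-\hat a')-(\hat B-\hat B')\big)$\\
$A$ & $\kappa_{Aa}=\frac1{23040}$, $\kappa_{Ab}=-\frac1{10800}$
 & $\frac1{5760}\hat a-\frac1{10800}\hat b$\\
$B$ & $\kappa_{Ba}=\frac5{4608}$, $\kappa_{Bc}=-\frac1{216}$
 & $\frac1{216}\hat c-\frac5{1152}\hat a$\\
\bottomrule
\end{tabular}
\end{center}

The first three vectors are zero. The last two have second component zero, so they are fixed by the map that fixes $d_1$ and exchanges $d_2$ and $d_3$. This map has determinant $-1$. The neighbouring tile therefore contributes the opposite vectors at $A$ and $B$, and \eqref{eq:ver} holds there too. Lemma~\ref{lem:rel} gives $\dim S^1_3(\T^*)\ge41$.

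\end{document}
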